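# State Evolution of First-Order Methods for Designs with Dependent Features

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the high-dimensional limit of general first-order methods, including approximate message passing (AMP) and gradient descent on nonconvex losses, when the samples are i.i.d. but their features are dependent and non-Gaussian. The design needs only bounded fourth moments of linear forms and a bounded normalized operator norm. The updates are Lipschitz and need not be separable across features. In the proportional regime, each empirical gradient behaves as a population gradient with a sample-specific reaction term, plus Gaussian noise. The proof combines a leave-one-out update formula with Stein's method. As applications, we obtain a Gaussian limit for the debiased iterate of every such method, and show that the classical state evolution of AMP holds if and only if quadratic forms of the features concentrate.

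## 1 Introduction

Suppose that $(x_1,y_1),\dots,(x_n,y_n)$ are i.i.d., with $x_i\in\mathbb R^p$ and $p$ of order $n$. Put $v_i=x_i/\sqrt n$, and let $V$ be the matrix with rows $v_i^\top$. A *first-order method* is a recursion, for $t=0,\dots,T$,

$$
\theta^t=g_t(\omega,u^0,\dots,u^{t-1}),\qquad h_i^t=\langle v_i,\theta^t\rangle,\qquad u^t=\sum_{i=1}^n v_i\,f_t(h_i^0,\dots,h_i^t;x_i,y_i). \tag{1}
$$

Here $\omega$ is an independent standard Gaussian vector, which can generate a random initialization or signal. The vector $u^t$ plays the role of an empirical gradient. For example, proximal gradient descent for the Lasso has $f_t=y-h^t$, and obtains $\theta^{t+1}$ by soft-thresholding $\theta^t+\gamma u^t$. AMP and momentum methods also have this form. So do methods with matrix iterates of fixed width, whose columns can be processed in consecutive steps.

For Gaussian designs, the law of (1) is described by *state evolution*, also called dynamical mean-field theory. The extensions known to us need independent entries or an invariance property of $V$. Neither is available for a general feature vector. Liu (2024) proved a stability formula for the debiased Lasso under correlated sub-Gaussian rows. That paper noted that Gaussian limits were open for such rows, and closed by suggesting that state evolution for AMP might extend to them.

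We show that a state evolution holds for these rows and for a much larger class. It takes the form

$$
u^t\approx b_t(\theta^0,\dots,\theta^t)+z^t, \tag{2}
$$

where $b_t$ is a deterministic population gradient and $z^t$ is Gaussian. The classical formulas must be modified: each sample acts back on itself through its own quadratic forms $v_i^\top R_{ts}v_i$, and these need not be the same for all samples.

**Contributions.**

- *State evolution.* Theorem 1 proves (2), a leave-one-out update formula, and the limiting empirical law of the fitted values. It assumes no independence among features, no concentration inequality for them, no model for the response, and no convexity.
- *Debiasing.* Theorem 2 shows that a leave-one-out correction of any iterate is asymptotically Gaussian around the population least squares coefficient.
- *AMP.* Theorem 8 shows that the classical state evolution holds for all Lipschitz denoisers exactly when quadratic forms concentrate. Sub-Gaussianity alone is not enough.
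- *Universality.* Theorem 9 gives conditions under which two data distributions produce the same dynamics, for nonlinear $f_t$ as well.

The number of iterations is fixed throughout, and we do not give convergence rates.

**Organization.** Section 2 reviews related work. Section 3 states the main results, and Section 4 proves them. Section 5 applies them to universality, and Section 6 concludes. Auxiliary results are proved in the appendices.

## 2 Related work

### 2.1 State evolution

AMP was introduced by Donoho, Maleki and Montanari (2009). Its Gaussian state evolution was proved by Bayati and Montanari (2011) with Bolthausen's conditioning technique, and extended to nonseparable updates by Berthier, Montanari and Nguyen (2020). General first-order methods were analyzed by Celentano, Cheng and Montanari (2021) and Gerbelot et al. (2024).

Universality for independent entries is due to Bayati, Lelarge and Montanari (2015), Chen and Lam (2021), Bao, Han and Xu (2023), Han (2024), and, for a class of nonseparable updates, Lovig, Wang and Fan (2025). Dudeja, Lu and Sen (2023) and Wang, Zhong and Fan (2024) treat matrices with sign or permutation invariance. Some of these works allow symmetric matrices or a growing number of iterations, which we do not. To our knowledge, none covers general i.i.d. rows.

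### 2.2 Minimizers under dependent designs

More is known about minimizers than about algorithms. El Karoui (2018) treats elliptical rows, Montanari and Saeed (2022) assume approximately Gaussian projections, and Lahiry and Sur (2024) allow block dependence.

The closest results in generality are those of Yaakoubi et al. (2026), Louart (2026) and Zhang et al. (2026), on convex empirical risk minimization with non-Gaussian data. In particular, Yaakoubi et al. split a test score into a possibly non-Gaussian projection on the mean estimator and a Gaussian fluctuation. Theorem 9 rests on a dynamical form of that decomposition. Condition (15) below comes from the Marchenko–Pastur theorem for dependent features (Bai and Zhou, 2008; Yaskov, 2016).

### 2.3 Debiasing and Stein's method

Debiased iterates were studied by Bellec and Tan (2024) for Gaussian designs and by Han and Xu (2024) for independent entries.

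Several of our tools are borrowed. Chatterjee (2010) combined the cavity method with Stein's method for spin glasses. Adding a small Gaussian noise to remove degeneracy follows Berthier, Montanari and Nguyen (2020). Our variance bound for a divergence follows Bellec and Zhang (2021), and Appendix D uses the second-order Poincaré argument of Chatterjee (2009).

## 3 Main results on state evolution

**Notations.** Everything may depend on $n$, except $T$ and the constant $L$ below. The letter $C$ denotes constants independent of $n$. We write $\|\cdot\|$ for the Euclidean or operator norm, $\|\cdot\|_F$ and $\|\cdot\|_*$ for the Frobenius and nuclear norms, and $\|U\|_{L^2}=(\mathbb E\|U\|^2)^{1/2}$. We abbreviate $u=(u^0,\dots,u^T)$ and $u^{<t}=(u^0,\dots,u^{t-1})$.

The pair $(x,y)$ is a fresh sample, and $\mathbb E_x$ integrates over it alone. We put $v=x/\sqrt n$ and $\Sigma=\mathbb Exx^\top$. The letter $N$ denotes a standard Gaussian vector.

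We write $U\simeq U'$ if the two can be coupled so that $\|U-U'\|/\sqrt n\to0$ in probability. By Kantorovich duality, this is equivalent to $\mathbb E\Phi(U)-\mathbb E\Phi(U')\to0$ uniformly over $n^{-1/2}$-Lipschitz $\Phi$ with $|\Phi|\le1$. The relation is transitive and is preserved by $C$-Lipschitz maps.

### 3.1 The limiting process

**Definition 1.** *Condition $\mathcal Q$* holds if, for some constant $L$:

1. $p\le Ln$, $\dim\omega\le Ln$, $\mathbb E\langle x,a\rangle^4\le L\|a\|^4$ for all $a$, $\|v\|\le L$ almost surely, and $\mathbb P(\|V\|\le L)\to1$.
2. Each $g_t$ is $L$-Lipschitz, and $\|g_t(0)\|\le L\sqrt n$.
3. Each $f_t(\cdot\,;x,y)$ is $L$-Lipschitz, and $\mathbb Ef_t(0;x,y)^4\le L$.

**Remark 1.** The almost sure bound is only a convenience. The bound on $\|V\|$ forces $\mathbb P(\|v\|>L)=o(1/n)$. Conditioning each sample on $\|v\|\le L$ therefore changes the law of the data by $o(1)$ in total variation, and changes $\Sigma$ by $o(1)$ in operator norm. In this sense item 1 covers all sub-Gaussian rows with bounded variance proxy, including those of Liu (2024).

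Item 1 implies, for deterministic $a$, scalar random $W$, and an independent copy $x'$ of $x$,

$$
\mathbb E\langle v,a\rangle^4\le C\|a\|^4/n^2,\qquad \|\mathbb E[xW]\|\le C\|W\|_{L^2},\qquad \mathbb E\langle x,x'\rangle^4\le Cn^2. \tag{3}
$$

**Definition 2 (State evolution).** Given $p\times p$ matrices $R_{ts}$ for $s<t$, and a path $\vartheta=(\vartheta^0,\dots,\vartheta^T)$, define functions of $(x,y)$ by

$$
\eta_t(\vartheta)=\langle v,\vartheta^t\rangle+\sum_{s<t}(v^\top R_{ts}v)\,\phi_s(\vartheta),\qquad \phi_t(\vartheta)=f_t(\eta_0(\vartheta),\dots,\eta_t(\vartheta);x,y). \tag{4}
$$

Put

$$
b_t(\vartheta)=n\,\mathbb E_x[v\,\phi_t(\vartheta)],\qquad K_{st}(\vartheta)=\mathbb E_x[xx^\top\phi_s(\vartheta)\phi_t(\vartheta)]. \tag{5}
$$

The state evolution is the process

$$
\bar\theta^t=g_t(\omega,\bar u^{<t}),\qquad \bar u^t=b_t(\bar\theta)+z^t. \tag{6}
$$

Here $z$ is centered Gaussian, independent of $\omega$, with $\mathbb Ez^sz^{t\top}=K_{st}:=\mathbb EK_{st}(\bar\theta)$. The matrix $R_t=(R_{t0},\dots,R_{t,t-1})$ is a solution, with $\|R_t\|=O(1)$, of

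$$
R_t\,\mathbb E[z^{<t}(z^{<t})^\top]=\mathbb E[\bar\theta^t(z^{<t})^\top]. \tag{7}
$$

The definition is recursive, in the order $\bar\theta^t$, $R_t$, $\phi_t$, $K_{\cdot t}$, $z^t$, $\bar u^t$. If $R_0,\dots,R_t$ are bounded, then $\mathbb E\eta_t(0)^4+\mathbb E\phi_t(0)^4\le C$ and

$$
|\eta_t(\vartheta)-\eta_t(\vartheta')|+|\phi_t(\vartheta)-\phi_t(\vartheta')|\le C\sum_{s\le t}|\langle v,\vartheta^s-\vartheta'^s\rangle|. \tag{8}
$$

By (3), $b_t$ is then $C$-Lipschitz, so $\bar\theta^{t+1}$ is $C$-Lipschitz in $(\omega,z^{\le t})$. By Gaussian integration by parts, its mean Jacobian along the support of $z^{\le t}$ is a bounded solution $R_{t+1}$ of (7). Thus the process exists.

The same induction gives $\mathbb E\phi_t(\bar\theta)^4\le C$ and $\|K\|\le C$, where $K=(K_{st})$. Hence $\bar\theta$ is a $C$-Lipschitz function of a standard Gaussian vector of dimension $O(n)$, and $\|\bar\theta\|/\sqrt n$ has bounded moments of all orders.

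The choice of solution in (7) does not affect the law of (6). Indeed, two solutions agree on the range of the covariance of $z^{<t}$, which contains $(x\phi_s(\bar\theta))_{s<t}$ almost surely.

Let $\theta_{(i)}$ denote the iterates of (1) when the $i$-th term is omitted from every sum.

**Theorem 1.** *Under condition $\mathcal Q$ the following hold.*

*(a) $(\omega,u)\simeq(\omega,\bar u)$, and hence $(\theta,u)\simeq(\bar\theta,\bar u)$.*

*(b) For each $t\le T$, in probability,*

$$
\frac1n\sum_{i=1}^n\big|h_i^t-\eta_t(\theta_{(i)};x_i,y_i)\big|^2\to0. \tag{9}
$$

*(c) For every $\varphi$ satisfying item 3 of Definition 1, in probability,*

$$
\frac1n\sum_{i=1}^n\varphi(h_i^0,\dots,h_i^T;x_i,y_i)-\mathbb E\,\varphi(\eta_0(\bar\theta),\dots,\eta_T(\bar\theta);x,y)\to0 .
$$

The noise $z$ is always Gaussian. The fitted values $\eta_t$ need not be, and they retain the non-Gaussian features of the data.

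### 3.2 A Gaussian limit for debiased iterates

Suppose in addition that $y$ is real, $\mathbb Ey^4\le L$, and $\Sigma\succeq I/L$. Let $\alpha=\sqrt n\,\Sigma^{-1}\mathbb E[xy]$, so that $\langle v,\alpha\rangle$ is the best linear predictor of $y$. Define

$$
\hat\theta^u=\theta^T+\Sigma^{-1}\sum_{i=1}^n v_i\big(y_i-\langle v_i,\theta^T_{(i)}\rangle\big). \tag{10}
$$

**Theorem 2.** *Under these assumptions and condition $\mathcal Q$,*

$$
\hat\theta^u\simeq\alpha+\Sigma^{-1}z,\qquad z\sim\mathcal N\big(0,\ \mathbb E[xx^\top(y-\langle v,\bar\theta^T\rangle)^2]\big).
$$

The linear model may be misspecified, and the objective that the method optimizes may be nonconvex.

## 4 Proof of the state evolution

### 4.1 Intuitions

Deleting sample $1$ removes a vector $c_tv_1$ from each $u^t$, where $c_t$ is a scalar of order one. If we add a small Gaussian noise to each $u^t$, then restoring the sample is the same as shifting that noise along $v_1$.

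The effect of this shift on $\langle v_1,\theta^t\rangle$ is a quadratic form in a Jacobian. Although the Jacobian is random, the quadratic form is almost a function of $v_1$ alone. This gives (4). The same formula, applied to a test function, gives a Stein identity for $u^t-b_t(\theta)$.

### 4.2 Auxiliary results

Lemmas 3–7 are proved in Appendices A–C.

**Lemma 3.** *Let $M$ be a random matrix independent of $v$. Suppose $\mathbb E\|M\|_F^2\le an$, and $\mathbb E\langle A,M\rangle^2\le\delta n\|A\|_F^2$ for every deterministic $A$. Then $\mathbb E(v^\top Mv)^2\le C\sqrt{a\delta}$.*

For $c\in\mathbb R^{T+1}$, write $c\otimes v=(c_0v,\dots,c_Tv)$.

**Lemma 4 (Linear response).** *Let $G=(G^0,\dots,G^T)$ be standard Gaussian in $\mathbb R^{p(T+1)}$, independent of $v$. Fix $B$ and $r$. Uniformly over $B$-Lipschitz $\Psi:\mathbb R^{p(T+1)}\to\mathbb R^p$,*

$$
\mathbb E\sup_{\|c\|\le r}\Big|\langle v,\Psi(G+c\otimes v)-\Psi(G)\rangle-\sum_sc_s\,v^\top J_sv\Big|\to0,
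$$

*where $J_s=\mathbb E[\Psi(G)G^{s\top}]=\mathbb E[\partial_s\Psi(G)]$ and $\partial_s$ is the Jacobian in the block $G^s$.*

**Lemma 5.** *With $\rho=1+(\|\vartheta\|+\|\vartheta'\|)/\sqrt n$,*

$$
\|K_{st}(\vartheta)-K_{st}(\vartheta')\|_F\le C\rho\|\vartheta-\vartheta'\|,\qquad \mathbb E\|K_{st}(\bar\theta)-K_{st}\|_F^2\le C\sqrt n.
$$

**Lemma 6 (Stein's criterion).** *Let $(\pi,\xi)$ be a random vector with $\xi\in\mathbb R^p$ integrable. Suppose that for each $B$,*

$$
\mathbb E\big[\langle\xi,\psi(\pi,\xi)\rangle-\operatorname{div}_\xi\psi(\pi,\xi)\big]=o(n)
$$

*uniformly over $B$-Lipschitz $\psi$ that are smooth in $\xi$ and satisfy $\|\psi\|\le B\sqrt n$. Then $(\pi,\xi)\simeq(\pi,N)$, with $N$ independent of $\pi$.*

The last lemma concerns approximate solutions of Definition 2. A *candidate* consists of:

- a centered Gaussian vector $z'$, and an independent random element $\omega'$ that determines $\omega$;
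- square-integrable functions $\theta'^t$ of $(\omega',z'^{<t})$, $u'^t$ of $(\omega',z')$, and $\phi'_t$ of $(\omega',z',x,y)$;
- matrices $R'_t$, with $\|R'_t\|\le B$, that solve (7) for $(\theta',z')$.

Put $\eta'_t=\langle v,\theta'^t\rangle+\sum_{s<t}(v^\top R'_{ts}v)\phi'_s$. The *defect* $\delta$ is the largest, over $s$ and $t$, of

$$
\begin{aligned}
D_1&=n^{-1/2}\|\theta'^t-g_t(\omega,u'^{<t})\|_{L^2}, &
D_2&=\|\phi'_t-f_t(\eta'_{\le t};x,y)\|_{L^2},\\
D_3&=n^{-1/2}\|u'^t-z'^t-n\mathbb E_x[v\phi'_t]\|_{L^2}, &
D_4&=n^{-1/2}\big\|\mathbb Ez'^sz'^{t\top}-\mathbb E[xx^\top\phi'_s\phi'_t]\big\|_*^{1/2}.
\end{aligned}
$$

**Lemma 7 (Stability).** *A candidate can be coupled with the state evolution, sharing $\omega$ and $(x,y)$, so that*

$$
n^{-1/2}\|(\bar\theta,\bar u)-(\theta',u')\|_{L^2}+\|(\eta(\bar\theta),\phi(\bar\theta))-(\eta',\phi')\|_{L^2}\le C(L,T,B)\,\delta.
$$

### 4.3 Proof of Theorem 1(a)

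**Deleting one sample.** Let $m_i=\sum_t|f_t(0;x_i,y_i)|$. Let $\mathcal E$ be the event that $\|V\|\le L$ and $\sum_im_i^2\le C_0n$. For large $C_0$, Chebyshev's inequality gives $\mathbb P(\mathcal E)\to1$. Let $\mathcal E_1\supseteq\mathcal E$ be the same event with sample $1$ deleted.

We take $(x,y)=(x_1,y_1)$, mark the run without this sample by a subscript $-$, and put $c_t=f_t(h_1^{\le t};x,y)$.

On $\mathcal E_1$, every step of the deleted run is $C$-Lipschitz. Hence $\|\theta_-\|+\|u_-\|\le C(\sqrt n+\|\omega\|)$, and adding a vector $e^t$ to each $u^t$ as it is produced changes $\theta^t$ by at most $C\|e^{<t}\|$. The full run is the deleted run with $e^t=c_tv$. By induction on $t$,

$$
\|c\|+\|h_1\|\le C\Big(m_1+\sum_t|\langle v,\theta_-^t\rangle|\Big)\quad\text{on }\mathcal E_1.
$$

Since $v$ is independent of the deleted run, (3) gives

$$
\mathbb E1_{\mathcal E_1}(\|c\|+\|h_1\|)^4\le C,\qquad \|\theta-\theta_-\|+\|u-u_-\|\le C\|c\|\ \text{ on }\mathcal E_1. \tag{11}
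$$

**Smoothing.** We prove (a) by induction on $T$, simultaneously for all methods and all $L$. For $T=0$ the induction hypothesis is empty. Fix $\varepsilon\in(0,1)$, take an independent standard Gaussian $G=(G^0,\dots,G^T)$, and consider the smoothed method

$$
\theta^t=g_t(\omega,w^{<t}),\qquad w^t=u^t+\varepsilon G^t.
$$

It has the form (1) with Gaussian input $(\omega,G)$, and satisfies $\mathcal Q$ with a constant independent of $\varepsilon$. In its state evolution, $\bar\theta^t$ is a Lipschitz function of $(\omega,z^{<t}+\varepsilon G^{<t})$. We take $R_{ts}$ to be its mean Jacobian in $z^s$. Then $R_{ts}=\varepsilon^{-1}\mathbb E[\bar\theta^tG^{s\top}]$, and its norm is bounded independently of $\varepsilon$.

In Steps 1–4, all symbols refer to the smoothed method, and constants may depend on $\varepsilon$. Let $\mathcal D$ consist of $\omega$ and samples $2,\dots,n$. Given $\mathcal D$, on $\mathcal E_1$, the pair $(\theta_-,w_-)$ is a $C$-Lipschitz function of $G$. The pair $(\theta,w)$ is *the same function evaluated at $G+\varepsilon^{-1}c\otimes v$*.

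**Step 1: the mean response.** The iterates $\theta^0,\dots,\theta^T$ are Lipschitz functions of $(\omega,G,u^{<T})$. The induction hypothesis and (11) therefore give $(G,\theta_-)\simeq(G,\bar\theta)$. By the moment bounds, we can extend the probability space of $(\mathcal D,G)$ by a copy $(\bar G,\bar\theta)$ of the state evolution variables such that

$$
\mathbb E1_{\mathcal E_1}\big(\|G-\bar G\|^4+\|\theta_--\bar\theta\|^4\big)=o(n^2). \tag{12}
$$

On $\mathcal E_1$, let $M_{ts}=\varepsilon^{-1}\mathbb E[\theta_-^tG^{s\top}\mid\mathcal D]$. This is a mean Jacobian divided by $\varepsilon$, so $\|M_{ts}\|\le C$. For deterministic $A$ with $\|A\|_F=1$, put

$$
\mu=\mathbb E\bar\theta^t,\qquad Q=\langle\theta_-^t-\mu,AG^s\rangle,\qquad \bar Q=\langle\bar\theta^t-\mu,A\bar G^s\rangle.
$$

Then $\varepsilon\langle A,M_{ts}-R_{ts}\rangle=\mathbb E[Q-\mathbb E\bar Q\mid\mathcal D]$, and

$$
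|Q-\bar Q|\le\|\theta_-^t-\bar\theta^t\|\,\|AG^s\|+\|G^s-\bar G^s\|\,\|A^\top(\bar\theta^t-\mu)\|.
$$

By the Gaussian Poincaré inequality and Gaussian concentration, $\|AG^s\|$ and $\|A^\top(\bar\theta^t-\mu)\|$ have bounded fourth moments, and $\operatorname{Var}\bar Q\le C$. With (12), this gives $\mathbb E1_{\mathcal E_1}\langle A,M_{ts}-R_{ts}\rangle^2=o(n)$, uniformly in $A$. Lemma 3 now shows that $1_{\mathcal E_1}v^\top(M_{ts}-R_{ts})v\to0$ in $L^2$.

**Step 2: the update formula.** Apply Lemma 4, conditionally on $\mathcal D$, to $G\mapsto\theta_-^t$. The lemma is uniform over bounded shifts, so it applies to the random shift $c/\varepsilon$, which is tight by (11). With Step 1,

$$
h_1^t=\langle v,\theta_-^t\rangle+\sum_{s<t}c_s\,v^\top R_{ts}v+o_P(1).
$$

Comparison with (4) and induction on $t$ give

$$
h_1^t=\eta_t(\theta_-)+o_P(1),\qquad c_t=\phi_t(\theta_-)+o_P(1). \tag{13}
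$$

**Step 3: a Stein identity.** Let $\psi=\psi(\omega,w)\in\mathbb R^p$ be any sequence of $B$-Lipschitz maps with $\|\psi\|\le B\sqrt n$. Put $\psi_-=\psi(\omega,w_-)$ and $J_s=\varepsilon^{-1}\mathbb E[\psi_-G^{s\top}\mid\mathcal D]$, so that $\|J_s\|\le C$ on $\mathcal E_1$. Lemma 4 and (13) give

$$
c_t\langle v,\psi\rangle=\phi_t(\theta_-)\langle v,\psi_-\rangle+\sum_{s\le T}\phi_t(\theta_-)\phi_s(\theta_-)\,v^\top J_sv+o_P(1).
$$

On $\mathcal E_1$, every term has a bounded second moment, by (3), (8) and (11). We may therefore take expectations, and interchange $\mathcal E$ and $\mathcal E_1$ at a cost of $o(1)$. Using exchangeability of the samples and then integrating out sample $1$,

$$
\begin{aligned}
\frac1n\mathbb E1_{\mathcal E}\langle u^t,\psi\rangle&=\mathbb E1_{\mathcal E}\,c_t\langle v,\psi\rangle\\
&=\frac1n\mathbb E1_{\mathcal E_1}\Big[\langle b_t(\theta_-),\psi_-\rangle+\sum_s\operatorname{tr}\big(K_{ts}(\theta_-)J_s\big)\Big]+o(1).
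\end{aligned}
$$

By Lemma 5 and (12), $\mathbb E1_{\mathcal E_1}\|K_{ts}(\theta_-)-K_{ts}\|_F=o(\sqrt n)$. Since $\|J_s\|_F\le C\sqrt n$, we may replace $K_{ts}(\theta_-)$ by $K_{ts}$. Moreover,

$$
\mathbb E1_{\mathcal E_1}\operatorname{tr}(K_{ts}J_s)=\varepsilon^{-1}\mathbb E1_{\mathcal E_1}\langle K_{ts}G^s,\psi_-\rangle.
$$

By (11), replacing $(\theta_-,\psi_-,\mathcal E_1)$ with $(\theta,\psi,\mathcal E)$ changes these expectations by $o(n)$.

Put $\tilde w^t=w^t-b_t(\theta)$ and $\Lambda=K+\varepsilon^2I$. Summing over $t$, we have shown that

$$
\mathbb E1_{\mathcal E}\big\langle\tilde w-\varepsilon^{-1}\Lambda G,\ \Psi(\omega,w)\big\rangle=o(n) \tag{14}
$$

for $B$-Lipschitz $\Psi$ with values in $\mathbb R^{p(T+1)}$ and $\|\Psi\|\le B\sqrt n$. The sequence $\Psi$ was arbitrary, so the bound is uniform.

**Step 4: the last innovation is Gaussian.** Under $\mathcal N(0,\Lambda)$, let $H$ be the regression matrix of the last block on the earlier blocks, and let $S$ be the conditional covariance. Then $\|H\|\le C$ and $\varepsilon^2I\preceq S\preceq CI$. Define

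$$
\pi=(\omega,w^{<T}),\qquad \xi=S^{-1/2}(\tilde w^T-H\tilde w^{<T}).
$$

The map $(\omega,w)\mapsto(\pi,\xi)$ and its inverse are $C$-Lipschitz. The last block of $\Lambda^{-1}\tilde w$ is $S^{-1/2}\xi$.

For $\psi(\pi,\xi)$ as in Lemma 6, use $\Psi=\Lambda^{-1}(0,\dots,0,S^{1/2}\psi)$ in (14). This gives

$$
\mathbb E1_{\mathcal E}\langle\xi,\psi\rangle=\varepsilon^{-1}\mathbb E1_{\mathcal E}\langle G^T,S^{1/2}\psi\rangle+o(n)=\mathbb E1_{\mathcal E}\operatorname{div}_\xi\psi+o(n).
$$

The second equality is Gaussian integration by parts. It holds because $G^T$ affects neither $\pi$ nor $\mathcal E$, and enters $\xi$ only through the term $\varepsilon S^{-1/2}G^T$.

Lemma 6, applied conditionally on $\mathcal E$, gives $(\pi,\xi)\simeq(\pi,N)$. The induction hypothesis gives $(\pi,N)\simeq(\bar\pi,N)$, where bars denote the state evolution counterparts.

In the state evolution, $\tilde w$ becomes $z+\varepsilon G\sim\mathcal N(0,\Lambda)$, which is independent of $\omega$. Hence $(\bar\pi,\bar\xi)$ has exactly the law of $(\bar\pi,N)$. Inverting the change of variables gives $(\omega,w)\simeq(\omega,\bar w)$.

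**Step 5: removing the noise.** Now mark the smoothed method by a superscript $\varepsilon$. Constants no longer depend on $\varepsilon$. On $\mathcal E$, the two runs satisfy

$$
\|u-w^\varepsilon\|+\|\theta-\theta^\varepsilon\|\le C\varepsilon\|G\|.
$$

The smoothed state evolution is a candidate for the original method, with $\omega'=(\omega,G)$, $D_1\le C\varepsilon$, and $D_2=D_3=D_4=0$. By Lemma 7 and Step 4, the bounded Lipschitz distance between the laws of $(\omega,u)/\sqrt n$ and $(\omega,\bar u)/\sqrt n$ has limit superior at most $C\varepsilon$. Letting $\varepsilon\downarrow0$ completes the induction. ∎

### 4.4 Proof of Theorem 1(b) and (c)

For (b), use (13) for the smoothed method to write

$$
h_1^t-\eta_t(\theta_-)=\big[h_1^t-h_1^{t,\varepsilon}\big]+\big[\eta^\varepsilon_t(\theta_-^\varepsilon)-\eta^\varepsilon_t(\theta_-)\big]+\big[\eta^\varepsilon_t(\theta_-)-\eta_t(\theta_-)\big]+o_P(1).
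$$

The first bracket is at most $C\varepsilon$ in $L^2$ on $\mathcal E$, by exchangeability and Step 5. The same bound holds for the second on $\mathcal E_1$, by (3) and (8).

For the third, the function $\vartheta\mapsto(\mathbb E_x|\eta_t^\varepsilon(\vartheta)-\eta_t(\vartheta)|^2)^{1/2}$ is $Cn^{-1/2}$-Lipschitz. At $\bar\theta$ it is at most $C\varepsilon$ in $L^2$, by Lemma 7 and (8). Also $\theta_-\simeq\bar\theta$, by (a) and (11).

It follows that $\limsup\mathbb E[1\wedge|h_1^t-\eta_t(\theta_-)|]\le C\varepsilon$ for every $\varepsilon$, so the difference tends to zero in probability. Its fourth moment on $\mathcal E_1$ is bounded, so exchangeability gives (9).

For (c), append a constant coordinate $1$ to $x$ and a zero coordinate to each $\theta^t$. Add one more step with $f_{T+1}=\varphi$. Condition $\mathcal Q$ is preserved, and the old matrices $R_{ts}$, padded with zeros, still solve (7).

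The last coordinate of $u^{T+1}/\sqrt n$ is the empirical average in (c). The last coordinate of $\bar u^{T+1}/\sqrt n$ is $\mathbb E_x\varphi(\eta(\bar\theta);x,y)+O_P(n^{-1/2})$. This has variance $O(1/n)$ by (8) and the Poincaré inequality, so (a) gives the claim. ∎

### 4.5 Proof of Theorem 2

The function $f_T$ affects neither $\theta^T$ nor $R_T$. We may therefore redefine it as

$$
f_T(h;x,y)=y-h^T+\sum_{s<T}(v^\top R_{Ts}v)\,f_s(h^{\le s};x,y).
$$

Condition $\mathcal Q$ still holds. Now $\phi_T(\vartheta)=y-\langle v,\vartheta^T\rangle$ and $b_T(\vartheta)=\Sigma(\alpha-\vartheta^T)$. Theorem 1(a) gives $\theta^T+\Sigma^{-1}u^T\simeq\alpha+\Sigma^{-1}z^T$.

By Theorem 1(b), the values $f_T(h_i;x_i,y_i)$ differ from the residuals in (10) by $o_P(1)$ in empirical mean square. Since $\|V\|=O_P(1)$, we get $\|\hat\theta^u-\theta^T-\Sigma^{-1}u^T\|=o_P(\sqrt n)$. ∎

## 5 Application in universality

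We say that *quadratic forms concentrate* if

$$
\sup_{\|A\|\le1}\mathbb E\big|v^\top Av-\operatorname{tr}(A\Sigma)/n\big|\to0. \tag{15}
$$

Since $\|v\|\le L$, the convergence then holds in every $L^k$. The condition holds for independent centered features with bounded fourth moments, and for centered features with a bounded Poincaré constant. It fails when $p\asymp n$ for the sub-Gaussian vector $x=\rho N$, where $\rho>0$ is an independent bounded scalar with a fixed nondegenerate law.

### 5.1 Approximate message passing

Keep the assumptions of Section 3.2, and suppose $\sigma^2:=\mathbb E(y-\langle v,\alpha\rangle)^2>0$. Let $\mathsf g_t:\mathbb R^p\to\mathbb R^p$ be $L$-Lipschitz with $\|\mathsf g_t(0)\|\le L\sqrt n$, and let $Y=(y_i)_{i\le n}$. Starting from $\theta^0=0$ and $r^0=Y$, AMP is the recursion

$$
\theta^{t+1}=\mathsf g_t(\theta^t+\Sigma^{-1}V^\top r^t),\qquad r^{t+1}=Y-V\theta^{t+1}+\beta_{t+1}r^t. \tag{16}
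$$

Its classical state evolution starts from $\tau_0^2=\mathbb Ey^2$. With $a^t=\alpha+\tau_t\Sigma^{-1/2}N$, it is

$$
\tau_{t+1}^2=\sigma^2+\tfrac1n\mathbb E\|\Sigma^{1/2}(\mathsf g_t(a^t)-\alpha)\|^2,\qquad \beta_{t+1}=\tfrac1n\mathbb E\operatorname{div}\mathsf g_t(a^t). \tag{17}
$$

**Theorem 8.** *Let the design satisfy item 1 of Definition 1. If (15) holds, then for every fixed $t$,*

$$
\theta^t+\Sigma^{-1}V^\top r^t\simeq\alpha+\tau_t\Sigma^{-1/2}N,\qquad \|r^t\|^2/n-\tau_t^2\to0\ \text{ in probability}.
$$

*Conversely, suppose the second conclusion holds at $t=1$ for every sequence of bounded linear maps $\mathsf g_0$, when $y\sim\mathcal N(0,1)$ is independent of $x$. Then (15) holds.*

*Proof.* The recursion has the form (1), with $f_0=y$ and $f_t=y-h^t+\beta_tf_{t-1}$. Apply Theorem 1(c) to $f_t^2\wedge M$ and let $M\to\infty$, using (11). This shows, with or without (15), that $\|r^t\|^2/n-\mathbb E\phi_t(\bar\theta)^2\to0$ in probability.

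Assume (15). Define a candidate recursively by $\theta'^0=0$ and

$$
\phi'_t=y-\langle v,\theta'^t\rangle,\qquad \mathbb Ez'^sz'^{t\top}=\mathbb E[\phi'_s\phi'_t]\,\Sigma,
$$

$$
u'^t=z'^t+\Sigma(\alpha-\theta'^t),\qquad \theta'^{t+1}=\mathsf g_t(\alpha+\Sigma^{-1}z'^t).
$$

By induction, $\mathbb E\phi_t'^2=\tau_t^2$. Take $R'_{t+1,t}=\mathbb E[\nabla\mathsf g_t(a^t)]\Sigma^{-1}$, and set the other blocks to zero. Then $D_1=D_3=0$.

The errors $e_t=f_t(\eta')-\phi'_t$ satisfy $e_0=0$ and

$$
e_t=\beta_te_{t-1}+(\beta_t-v^\top R'_{t,t-1}v)\,\phi'_{t-1}.
$$

Since $\beta_t=\operatorname{tr}(R'_{t,t-1}\Sigma)/n$, condition (15) and Hölder's inequality give $D_2\to0$. By duality of the nuclear and operator norms,

$$
D_4^2=\max_{s,t}\sup_{\|A\|\le1}\mathbb E\big[(v^\top Av-\operatorname{tr}(A\Sigma)/n)\,\phi'_s\phi'_t\big]\to0.
$$

Lemma 7 and Theorem 1 give both conclusions.

For the converse, we have $\alpha=0$ and $\tau_0=1$. Take $\mathsf g_0(a)=A\Sigma a$, with $A$ symmetric and $\|A\|\le1$. Definition 2 gives $K_{00}=\Sigma$, $\bar\theta^1=Az^0$, $R_{10}=A$, and

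$$
\phi_1(\bar\theta)=(1+\beta_1-v^\top Av)\,y-\langle v,Az^0\rangle.
$$

Since $\beta_1=\mathbb Ev^\top Av$, it follows that $\mathbb E\phi_1(\bar\theta)^2=\tau_1^2+\operatorname{Var}(v^\top Av)$. The variance must therefore tend to zero for every such sequence $A$, which is (15). ∎

The proof is unaffected by $o(1)$ errors in $\Sigma$, $\sigma$ and $\alpha/\sqrt n$. For unbounded rows, these parameters may therefore be computed without the conditioning in Remark 1.

### 5.2 General first-order methods

When $f_t$ is nonlinear, the law of the data matters beyond its covariance. Under (15), it matters only along the span of the $T+1$ mean iterates.

Run the same method on two data laws, $(x,y)$ and $(x^\circ,y^\circ)$, with $f_t$ not depending on $x$. Let $\mu^t=\mathbb E\bar\theta^{\circ t}$, and write $v^\top\mu=(\langle v,\mu^t\rangle)_{t\le T}$.

**Theorem 9.** *Suppose both laws satisfy $\mathcal Q$ and (15), and $\|\Sigma-\Sigma^\circ\|\to0$. Suppose also that*

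$$
\sup_F\big\|\mathbb E[(1,x)F(v^\top\mu,y)]-\mathbb E[(1,x^\circ)F(v^{\circ\top}\mu,y^\circ)]\big\|\to0, \tag{18}
$$

*where $F$ ranges over functions with $|F|\le1$ that are $1$-Lipschitz in the first argument. Then $(\omega,\theta,u)\simeq(\omega,\theta^\circ,u^\circ)$.*

The proof is in Appendix D. Under a sign symmetry, (18) is automatic.

**Corollary 10.** *Assume $\mathcal Q$ and (15). Suppose $x$ is centered and independent of $y$, each $g_t$ is odd, and no $f_t$ depends on $x$. Then $(\theta,u)$ has the same limit, in the sense of $\simeq$, as for Gaussian rows $\mathcal N(0,\Sigma)$.*

*Proof.* Let $x^\circ$ be Gaussian, conditioned as in Remark 1, and independent of $y^\circ=y$. Its symmetry makes each $b_t^\circ$ odd. Hence $\bar\theta^\circ$ is an odd function of $(\omega,z)$, and $\mu=0$. Both expectations in (18) then equal $(\mathbb EF(0,y),0)$. ∎

In this corollary $y$ represents exogenous noise. A random signal enters as $\theta^0=g_0(\omega)$, and the response is a function of $(h^0,y)$. For example, the corollary covers gradient descent on a fixed-width index model with a Gaussian signal and a Gaussian initialization, whenever the loss gradients satisfy item 3 of Definition 1.

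## 6 Conclusion and future work

Independence of the features is not needed for state evolution. With i.i.d. samples and bounded fourth moments, the fluctuations of a first-order method are driven by Gaussian noise. Dependence enters through the population gradient, the noise covariance, and the reaction coefficients $v^\top R_{ts}v$.

Our induction gives no useful rate, and it controls the iterates in normalized Euclidean norm, not in each coordinate. Entrywise bounds, and horizons that grow with $n$, would need a quantitative treatment of the smoothing step. It would also be useful to estimate the reaction coefficients from a single run, which would remove the refitting in (10).

## Appendix A. Control of random quadratic forms

**Proof of Lemma 3.** On the Hilbert space of $p\times p$ matrices, consider the positive operators $\mathcal M=\mathbb E[M\otimes M]$ and $\mathcal V=\mathbb E[vv^\top\otimes vv^\top]$. By independence,

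$$
\mathbb E(v^\top Mv)^2=\operatorname{tr}(\mathcal M\mathcal V)\le\|\mathcal M\|_F\|\mathcal V\|_F.
$$

We have $\|\mathcal M\|_F^2\le\|\mathcal M\|\operatorname{tr}\mathcal M\le a\delta n^2$. By (3), $\|\mathcal V\|_F^2=\mathbb E\langle v,v'\rangle^4\le C/n^2$. ∎

**Proof of Lemma 4.** Fix a matrix $A$. Let $F$ be the vector field whose $s$-th block is $A^\top(\Psi-\mathbb E\Psi)$ and whose other blocks vanish. Then $\operatorname{div}F=\langle A,\partial_s\Psi\rangle$. The Poincaré inequality gives

$$
\mathbb E\|F\|^2\le\mathbb E\|\nabla F\|_F^2\le B^2\|A\|_F^2,\qquad \operatorname{Var}\langle G,F\rangle\le4B^2\|A\|_F^2.
$$

For Lipschitz $F$, the second-order Stein identity (Bellec and Zhang, 2021) states that

$$
\mathbb E(\langle G,F\rangle-\operatorname{div}F)^2=\mathbb E\|F\|^2+\mathbb E\operatorname{tr}[(\nabla F)^2].
$$

The right side is at most $2B^2\|A\|_F^2$. Hence $\operatorname{Var}\langle A,\partial_s\Psi\rangle\le12B^2\|A\|_F^2$. Also $\mathbb E\|\partial_s\Psi-J_s\|_F^2\le B^2p$. By Lemma 3,

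$$
\Delta_s(G,v):=v^\top(\partial_s\Psi(G)-J_s)v\quad\text{satisfies}\quad\mathbb E\Delta_s^2\le Cn^{-1/2}.
$$

For fixed $c$, the expression in the lemma equals $\int_0^1\sum_sc_s\Delta_s(G+\lambda c\otimes v,v)\,d\lambda$ almost surely. Given $v$, the density of $G+\lambda c\otimes v$ relative to $G$ has second moment at most $e^{r^2L^2}$. By Cauchy–Schwarz, the expression is $O(n^{-1/4})$ in $L^1$.

The expression is also $C$-Lipschitz in $c$. Take a finite net of $\{\|c\|\le r\}$, let $n\to\infty$, and then refine the net. ∎

**Proof of Lemma 5.** Let $a(\vartheta)=\phi_s(\vartheta)\phi_t(\vartheta)$, viewed as an element of $L^2(x,y)$. By (3), (8) and Hölder's inequality,

$$
\|a(\vartheta)-a(\vartheta')\|_{L^2}\le C\rho\,\|\vartheta-\vartheta'\|/\sqrt n.
$$

For any $W\in L^2(x,y)$, with $W'$ its value at an independent sample,

$$
\|\mathbb E[xx^\top W]\|_F^2=\mathbb E[\langle x,x'\rangle^2WW']\le Cn\,\mathbb EW^2.
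$$

These two bounds give the first claim.

Next, let $k$ be the covariance, over $\bar\theta$, of $a(\bar\theta;x,y)$ and $a(\bar\theta;x',y')$. This kernel defines a positive operator on $L^2(x,y)$ with trace at most $C$. For $\|W\|_{L^2}=1$, the first display and the Poincaré inequality give $\operatorname{Var}(\mathbb E_x[Wa(\bar\theta)])\le C/n$. So the operator has norm at most $C/n$, and $\mathbb Ek^2\le C/n$. By (3),

$$
\mathbb E\|K_{st}(\bar\theta)-K_{st}\|_F^2=\mathbb E[\langle x,x'\rangle^2k]\le C\sqrt n.\qquad∎
$$

## Appendix B. Proof of Stein's criterion

Let $\Phi$ be bounded and $n^{-1/2}$-Lipschitz. We use the regularization of Lasry and Lions (1986). Take the inf-convolution of $\Phi$ with $\|\cdot\|^2/(4\delta n)$, followed by the sup-convolution with $-\|\cdot\|^2/(2\delta n)$. In every dimension, the result $\Phi_\delta$ is differentiable and satisfies

$$
|\Phi-\Phi_\delta|\le\delta,\qquad \|\nabla\Phi_\delta\|\le n^{-1/2},\qquad \operatorname{Lip}(\nabla\Phi_\delta)\le\frac1{\delta n}.
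$$

Let $P_\tau$ be the Ornstein–Uhlenbeck semigroup acting on $\xi$, and put $\psi_\tau=nP_\tau\nabla_\xi\Phi_\delta$. For $\tau>0$, this map is smooth in $\xi$, bounded by $\sqrt n$, and $\delta^{-1}$-Lipschitz. Differentiating $P_\tau\Phi_\delta$ in $\tau$ gives

$$
\mathbb E\Phi_\delta(\pi,\xi)-\mathbb E\Phi_\delta(\pi,N)=\frac1n\int_0^\infty e^{-\tau}\,\mathbb E\big[\langle\xi,\psi_\tau\rangle-\operatorname{div}_\xi\psi_\tau\big]\,d\tau=o(1),
$$

uniformly in $\Phi$. Letting $\delta\downarrow0$ proves Lemma 6. ∎

## Appendix C. Stability of the state evolution

We prove Lemma 7. Write $\zeta'=(x\phi'_t)_{t\le T}$, $K'=\mathbb Ez'z'^\top$ and $K''=\mathbb E\zeta'\zeta'^\top$. Realize $z'=K'^{1/2}N$, and put $z''=K''^{1/2}N$. The Powers–Størmer inequality $\|A^{1/2}-B^{1/2}\|_F^2\le\|A-B\|_*$, for positive semidefinite matrices, gives

$$
\|z'-z''\|_{L^2}\le C\delta\sqrt n.
$$

Let $\zeta^t=x\phi_t(\bar\theta)$. We construct $z$ so that $(z,z'')$ is Gaussian with the same second moment matrix as $(\zeta,\zeta')$.

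Suppose $z^{<t}$ has been constructed, which determines $\bar\theta^{\le t}$ and $\zeta^{\le t}$. Write the least squares decomposition $\zeta^t=A(\zeta^{<t},\zeta')+e$. Define $z^t$ to be $A(z^{<t},z'')$ plus a fresh $\mathcal N(0,\mathbb Eee^\top)$ vector. This preserves the equality of second moments. The resulting $z$ is independent of $\omega'$ and has the law required by Definition 2.

Let $\Pi$ be the orthogonal projection in $L^2$ onto the linear span of the coordinates of $N$ and $z$. A Gaussian variable in this span that is orthogonal to $z^{<t}$ is independent of $(\omega,z^{<t})$. So (7) gives $\Pi\bar\theta^t=R_tz^{<t}$. In the same way, $\Pi\theta'^t=R'_tz'^{<t}$.

Put $d_t=n^{-1/2}\|\bar\theta^t-\theta'^t\|_{L^2}$. Since $\Pi$ is a contraction,

$$
\|R_t\zeta^{<t}-R'_t\zeta'^{<t}\|_{L^2}=\|R_tz^{<t}-R'_tz''^{<t}\|_{L^2}\le(d_t+C\delta)\sqrt n.
$$

By (4),

$$
\eta_t(\bar\theta)-\eta'_t=\langle v,\bar\theta^t-\theta'^t\rangle+n^{-1/2}\langle v,R_t\zeta^{<t}-R'_t\zeta'^{<t}\rangle.
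$$

Using (3) for the first term and $\|v\|\le L$ for the second, this has $L^2$ norm at most $C(d_t+\delta)$. Therefore

$$
\ell_t:=\|\phi_t(\bar\theta)-\phi'_t\|_{L^2}\le C\Big(\delta+\sum_{s\le t}d_s\Big).
$$

Next, $\|z^t-z''^t\|_{L^2}=\|\zeta^t-\zeta'^t\|_{L^2}\le L\sqrt n\,\ell_t$. By (3), $\|b_t(\bar\theta)-n\mathbb E_x[v\phi'_t]\|_{L^2}\le C\sqrt n\,\ell_t$. Hence

$$
\|\bar u^t-u'^t\|_{L^2}\le C\sqrt n\,(\delta+\ell_t),\qquad d_{t+1}\le C\Big(\delta+\sum_{s\le t}\ell_s\Big).
$$

Since $d_0\le\delta$, induction on $t$ finishes the proof. ∎

## Appendix D. Proof of Theorem 9

### D.1 Fluctuations around the mean path

**Lemma 11.** *Assume item 1 of Definition 1 and (15). Let $\vartheta=(\vartheta^0,\dots,\vartheta^k)$, with $k$ fixed, be a $C$-Lipschitz function of an independent standard Gaussian vector of dimension $O(n)$. Put*

$$
\mu=\mathbb E\vartheta,\qquad \tilde\vartheta=\vartheta-\mu,\qquad \Gamma_{rs}=\tfrac1n\mathbb E\langle\tilde\vartheta^r,\Sigma\tilde\vartheta^s\rangle.
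$$

*Let $F(a,y)$ and its first two derivatives in $a$ be bounded by $C$. Put $\bar F(a,y)=\mathbb EF(a+\gamma,y)$, where $\gamma\sim\mathcal N(0,\Gamma)$. Then*

$$
\mathbb EF(v^\top\vartheta,y)=\mathbb E\bar F(v^\top\mu,y)+o(1),
$$

$$
\mathbb E_x[xF(v^\top\vartheta,y)]=\mathbb E[x\bar F(v^\top\mu,y)]+\frac1{\sqrt n}\sum_s\mathbb E[\partial_s\bar F(v^\top\mu,y)]\,\Sigma\tilde\vartheta^s+o_{L^2}(1).
$$

*Proof.* We first claim that the conditional law of $v^\top\tilde\vartheta$ given $v$ approaches $\mathcal N(0,\Gamma)$, in probability, in bounded Lipschitz distance.

Replacing $\vartheta$ by its Ornstein–Uhlenbeck average $P_\tau\vartheta$ changes $v^\top\tilde\vartheta$ by $O(\sqrt\tau)$ in $L^2$, and changes $\Gamma$ by $O(\sqrt\tau)$. It therefore suffices to prove the claim for $P_\tau\vartheta$ with $\tau$ fixed.

The Jacobians $J_s$ of this average are bounded in operator norm. They are also $C_\tau$-Lipschitz in Frobenius norm, by integration by parts and Bessel's inequality $\|\mathbb E[UN^\top]\|_F\le\|U\|_{L^2}$. The same two properties hold for

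$$
M_{rs}=J_r\Big(\int_0^\infty e^{-\lambda}P_\lambda J_s\,d\lambda\Big)^{\!\top}.
$$

The Poincaré inequality and Lemma 3 give $v^\top(M_{rs}-\mathbb EM_{rs})v\to0$ in $L^2$.

The Gaussian covariance identity is

$$
\operatorname{Cov}(F_1,F_2)=\int_0^\infty e^{-\lambda}\,\mathbb E\langle P_\lambda\nabla F_1,\nabla F_2\rangle\,d\lambda.
$$

It shows that $\mathbb EM_{rs}=\mathbb E\tilde\vartheta^r\tilde\vartheta^{s\top}$. By (15),

$$
e(v):=\max_{r,s}\mathbb E\big[\,|v^\top M_{rs}v-\Gamma_{rs}|\ \big|\ v\big]\to0\quad\text{in }L^1.
$$

The same identity shows that the conditional characteristic function $\chi$ of $v^\top\tilde\vartheta$ satisfies $\|\nabla\chi(a)+\Gamma a\,\chi(a)\|\le C\|a\|e(v)$. Integration along rays gives

$$
|\chi(a)-e^{-a^\top\Gamma a/2}|\le C\|a\|^2e(v).
$$

Since $\Gamma$ is bounded, Lévy's continuity theorem proves the claim. The first formula of the lemma follows.

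Let $D$ be the error in the second formula. The claim and (3) give $\|\mathbb ED\|\to0$. By (3), the vector $\psi=\sqrt n(D-\mathbb ED)$ is a centered $C$-Lipschitz function of the same Gaussian vector. Moreover,

$$
\mathbb E\|D-\mathbb ED\|^2=\mathbb E[\langle v,\psi\rangle F(v^\top\vartheta,y)]-\sum_s\mathbb E[\partial_s\bar F(v^\top\mu,y)]\,\tfrac1n\mathbb E\langle\psi,\Sigma\tilde\vartheta^s\rangle.
$$

Apply the claim to the enlarged family $(\vartheta,\psi)$. The variable $\langle v,\psi\rangle$ has a bounded fourth moment, so the first term is within $o(1)$ of its Gaussian counterpart. By Gaussian integration by parts, that counterpart equals the sum on the right. Hence $\|D\|_{L^2}\to0$. ∎

### D.2 Comparison of the two state evolutions

Take $(z',\theta',u',R')$ from the state evolution of the law $(x^\circ,y^\circ)$. Put $q_{ts}=\operatorname{tr}(R'_{ts}\Sigma)/n$, and define

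$$
\Phi_t(a,y)=f_t\Big(\big(a_s+\textstyle\sum_{r<s}q_{sr}\Phi_r(a,y)\big)_{s\le t};\,y\Big),\qquad \phi'_t=\Phi_t(v^\top\theta',y).
$$

This is a candidate for the law $(x,y)$, and $D_1=0$.

By (15), Hölder's inequality and induction on $t$, we have $D_2\to0$. The same argument gives $\phi_t^\circ(\theta')=\Phi_t(v^{\circ\top}\theta',y^\circ)+o_{L^2}(1)$. As in the proof of Theorem 8, under either law the matrix $\mathbb E[xx^\top\Phi_s\Phi_t]$ equals $\mathbb E[\Phi_s\Phi_t]\Sigma$ up to $o(n)$ in nuclear norm.

Thus $D_3$ and $D_4$ tend to zero provided that

$$
\mathbb E_x[x\,\Phi_t(v^\top\theta',y)]\qquad\text{and}\qquad\mathbb E[\Phi_s\Phi_t(v^\top\theta',y)]
$$

agree under the two laws, up to $o_{L^2}(1)$ and $o(1)$ respectively.

Clip each $\Phi_t$ at $\pm M$, and convolve it in $a$ with a Gaussian of width $1/M$. By the fourth moment bounds and (3), this changes both quantities by $O(1/M)$. For fixed $M$, apply Lemma 11 under each law, to the modified functions and to their products. The resulting expressions agree up to $o(1)$, by (18) and $\|\Sigma-\Sigma^\circ\|\to0$.

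Letting $M\to\infty$ shows that the defect tends to zero. Lemma 7 and Theorem 1(a) complete the proof. ∎
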